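\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\drar}{\dashrightarrow}
\DeclareMathOperator{\fibgen}{fib.gen}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
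\numberwithin{equation}{section}

\begin{document}

\title{Fibering genus for smooth hypersurfaces of degree $d\geq n+1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fibering genus of a variety is the least genus of the general fiber of a rational fibration in curves.
For Fano and Calabi--Yau hypersurfaces of dimension $n$, the known lower bounds that grow with $n$ have order $\sqrt n$, and they apply to very general hypersurfaces.
We prove linear lower bounds that hold for every smooth complex hypersurface.
The fibering genus is at least $(n+1)/2$ in the Calabi--Yau case, and it exceeds $n/5$ in the Fano case of index one, provided that $n\geq 40$.
For threefolds in $\pp^4$ we obtain the sharp bound, and we characterize when it is attained.
In particular, every smooth quintic threefold has fibering genus $3$.
\end{abstract}

\maketitle

\section{Introduction}

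One way to measure how far a variety is from being rational is to look at the curves that sweep it out.
If arbitrary covering families are allowed, this gives no information on a Fano variety, which is covered by rational curves.
The situation changes if exactly one curve of the family is required to pass through a general point.
This leads to the \emph{fibering genus} $\fibgen(X)$, the least geometric genus of the general fiber of a rational fibration in curves $X\drar B$.

Let $X\subset\pp^{n+1}$ be a smooth complex hypersurface of degree $d$.
Projecting from a line, we get $\fibgen(X)\leq\frac12(d-1)(d-2)$.
If the line lies on $X$, we get $\fibgen(X)\leq\frac12(d-2)(d-3)$.
Lower bounds usually come from the positivity of $K_X$.
In this way, Chen, Church, Ji, and Stapleton deduce from \cite{BDELU} that $\fibgen(X)\geq 2(d-n)-3$ for every smooth $X$ with $d\geq n+2$, and they suspect that this is far from optimal \cite[Example 2.4]{CCJS}.
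Such arguments give very little when $K_X$ is trivial, and nothing when $X$ is Fano.
Thus, we have the following problem.

\begin{problem}\label{problem}
Bound from below the fibering genus of an arbitrary smooth hypersurface $X\subset\pp^{n+1}$ of degree $d\geq n+1$.
In particular, does $\fibgen(X)$ tend to infinity with $n$, uniformly in $X$?
\end{problem}

For surfaces in $\pp^3$, the fibering genus was determined by Konno \cite{Kon08}.
It was then studied by Ein and Lazarsfeld for K3 and abelian surfaces \cite{EL20}, and by Voisin for hyper-K\"ahler manifolds \cite{Voi22}.
For $d=n+1$, birational superrigidity gives $\fibgen(X)\geq1$ for every smooth $X$, see \cite{IM71,dF13}.
For a general such $X$, fibrations with fibers of Kodaira dimension zero were studied by Cheltsov \cite{Che00}.
We refer to \cite[\S1.1]{CCJS} for other results on fibrations of genus at most $2$.

The known bounds that grow with $n$ in the Fano and Calabi--Yau range rely on Koll\'ar's degeneration to positive characteristic \cite{Kol95}.
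By \cite[Theorem B]{CCJS}, a very general hypersurface of degree $d\geq n+2-\frac14\sqrt{n+2}$ satisfies
\[
\fibgen(X)\geq\tfrac15\sqrt{n+2}-1.
\]
Recently, Fiammengo refined this method for maps to ruled varieties and conic bundles \cite{Fia26}.
Degeneration arguments do not reach every smooth member of the family.

In this work, we answer the question in Problem \ref{problem} affirmatively, with a linear bound.
For threefolds, we find the optimal bound.

\begin{theorem}\label{thm:main}
Let $X\subset\pp^{n+1}$ be any smooth complex hypersurface of degree $d$ and dimension $n\geq3$.
Then, the following holds:
\begin{itemize}
\item[(1)] if $d=n+1$ and $n\geq40$, then
\[
\fibgen(X)\geq1+\frac{\sqrt2-1}{2}\,n>\frac n5;
\]
\item[(2)] if $d\geq n+2$, then $\fibgen(X)\geq\frac12(d-1)(d-n-1)$; and
\item[(3)] if $n=3$ and $d\geq5$, then $\fibgen(X)\geq\frac12(d-2)(d-3)$, and equality holds if and only if $X$ contains a line.
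\end{itemize}
\end{theorem}

\begin{remark}
For $d=n+1$ and $d=n+2$, Theorem \ref{thm:main} improves the order of growth in \cite{CCJS} from $\sqrt n$ to $n$, and it removes the generality assumption.
In these two degrees, we do not determine the true order of growth, as the upper bound is quadratic.
We also obtain no bound on the fibering genus in Fano index at least two.
When $d$ is much larger than $n$, adjunction already gives a bound asymptotic to $d^2/2$, and part (2) only improves the lower order terms.
\end{remark}

\begin{remark}
The proof combines two inequalities between the genus $g$ and the degree $e$ of a general fiber.
The first one, $2g-2\geq e(2d-n-2-e)$, handles fibers of small degree.
It comes from the vanishing of an infinitesimal Abel--Jacobi map.
The idea of producing holomorphic forms on families of curves from the cohomology of a hypersurface was used for rational curves by de Jong and Starr \cite{dJS04} and by Beheshti and Starr \cite{BS08}.

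The second one bounds $(2g-2)/e$ from below by a positive number, and it handles fibers of large degree.
It is a quantitative form of the Noether--Fano method.
To control isolated non-klt points, we follow de Fernex \cite{dF13} and Zhuang \cite[Theorem 1.6]{Zhu20}, and we adapt their use of Nadel vanishing to a pencil of hyperplane sections with singular total space.
The passage to such a pencil is modeled on Pukhlikov's work on general hypersurfaces of index two \cite{Puk16}.
\end{remark}

We single out the Calabi--Yau case.

\begin{corollary}\label{cor:CY}
Every smooth Calabi--Yau hypersurface of dimension $n\geq3$ has fibering genus at least $(n+1)/2$.
Every smooth quintic threefold has fibering genus exactly $3$.
\end{corollary}

The proof of Theorem \ref{thm:main} also constrains fibers of higher dimension.

\begin{corollary}\label{cor:volume}
Let $X\subset\pp^{n+1}$ be a smooth hypersurface of degree $n+1$, with $n\geq40$.
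Let $X\drar B$ be a rational fibration with $\dim B\geq2$, and let $F$ be a smooth projective model of its general fiber.
Then, $F$ is of general type, and
\[
\vol(K_F)\geq(\sqrt2-1)^{\dim F}\cdot\frac{n+3}{2}.
\]
\end{corollary}

The assumption $\dim B\geq2$ is necessary, since the smooth hyperplane sections of $X$ have trivial canonical class.

\subsection*{Structure of the paper}
In \S\ref{sec:prelim}, we state the results on thresholds and multiplicities that we use, and we bound the threshold of a finite scheme imposing independent conditions in low degree.
In \S\ref{sec:degree}, we prove the Abel--Jacobi inequality.
Then, we turn to the case $d=n+1$.
In \S\ref{sec:mobile}, we show that a mobile linear system either has mild singularities, or has large multiplicity along a linear section of codimension two.
The second alternative is treated in \S\ref{sec:pencil}, by blowing up this linear section.
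Theorem \ref{thm:main} and its corollaries are proved in \S\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

This section fixes the notation and records the tools used in the proofs.

\subsection{Terminology and conventions}
We work over $\mathbb{C}$.
Throughout, $X\subset\pp^{n+1}$ is a smooth hypersurface of dimension $n\geq3$ and degree $d\geq n+1$.
We write $H$ for the hyperplane class and for all its pull-backs.
Recall that $\operatorname{Pic}(X)=\zz H$, that $K_X\sim(d-n-2)H$, and that every hyperplane section of $X$ has finitely many singular points.

A \emph{rational fibration} is a dominant rational map $f\colon X\drar B$ with irreducible general fiber and $0<\dim B<n$.
We take $B$ smooth and projective.
We choose a birational morphism $\pi\colon\widetilde X\to X$ from a smooth projective variety such that $\tilde f=f\circ\pi$ is a morphism.
By a \emph{general fiber} of $f$, we mean a general fiber $F$ of $\tilde f$.
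It is smooth, it maps birationally onto its image in $X$, and $K_F\sim K_{\widetilde X}|_F$.
Its \emph{degree} is $H^{\dim F}\cdot F$.

Let $V$ be a normal Gorenstein variety.
A \emph{valuation} over $V$ always means $v=\ord_E$ for a prime divisor $E$ on a resolution of $V$.
We write $c_V(v)$ for its center and $A_V(v)$ for its log discrepancy.
We say that $v$ is \emph{exceptional} if $\codim c_V(v)\geq2$.
If $V$ is smooth, then $A_V(v)\geq\codim c_V(v)$.
A linear system is \emph{mobile} if it has no fixed component.

\subsection{Log canonical thresholds}
Assume that $V$ is klt, and let $\fa$ be a non-zero ideal sheaf.
The log canonical threshold $\lct(V,\fa)$ is the infimum of $A_V(v)/v(\fa)$ over all valuations.
For a closed point $x$, we define $\lct_x(V,\fa)$ by allowing only the valuations whose center contains $x$.

We refer to \cite[Chapter 9]{Laz04} for the multiplier ideal $\cJ(\fa^c)$, and to \cite[\S2]{Kol97} for Nadel vanishing in the relative setting.
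The zero locus of $\cJ(\fa^c)$ is the union of the centers of the divisors on a log resolution that satisfy $A_V(v)\leq c\,v(\fa)$.
By definition, every valuation satisfies
\begin{equation}\label{eq:multiplier}
v(\cJ(\fa^c))>c\,v(\fa)-A_V(v).
\end{equation}
Takagi's summation formula \cite[Theorem 3.2]{Tak06} states that $\cJ((\fa+\fb)^c)=\sum_{\alpha+\beta=c}\cJ(\fa^\alpha\fb^\beta)$ on any normal $\qq$-Gorenstein variety.
If $c>\lct_x(V,\fa)+\lct_x(V,\fb)$, then every summand vanishes at $x$.
Hence, we have
\begin{equation}\label{eq:sum}
\lct_x(V,\fa+\fb)\leq\lct_x(V,\fa)+\lct_x(V,\fb).
\end{equation}

The Koll\'ar--Shokurov connectedness theorem rests on the fact that the constants surject onto the functions on a non-klt scheme.
In our situation, the constants are replaced by forms of low degree, and we use the surjectivity through the following lemma.

\begin{lemma}\label{lem:finite}
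Let $Y\subset\pp^N$ be a smooth hypersurface, and let $\Sigma\subset Y$ be a non-empty finite subscheme.
Assume that $H^0(\pp^N,\cO(k))\to H^0(\Sigma,\cO_\Sigma(k))$ is surjective for some $k\geq0$.
Then, we have
\[
\lct(Y,\cI_{\Sigma/Y})\geq\frac{N}{k+1}-1.
\]
\end{lemma}

\begin{proof}
Let $\cI$ be the ideal of $\Sigma$ in $\pp^N$.
By assumption, $H^1(\cI(k))=0$.
For $i\geq2$, we have $H^i(\cI(k+1-i))=H^i(\cO_{\pp^N}(k+1-i))=0$.
Thus, $\cI$ is $(k+1)$-regular, and $\cI(k+1)$ is globally generated.
In particular, $N$ general sections of $\cI(k+1)$ cut out a finite scheme of length $(k+1)^N$.
So, the Hilbert--Samuel multiplicity $e_x(\cI)$ is at most $(k+1)^N$ at every $x\in\Sigma$.
By the inequality $e_x(\cI)\cdot\lct_x(\pp^N,\cI)^N\geq N^N$ of \cite[Theorem 0.1]{dFEM04}, we get $\lct_x(\pp^N,\cI)\geq N/(k+1)$.

Analytically near $x$, the space $\pp^N$ is the product of $Y$ and a disc with coordinate $y$, and $\cI$ is the sum of $(y)$ and the pull-back of $\cI_{\Sigma/Y}$.
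Then, \eqref{eq:sum} gives $\lct_x(\pp^N,\cI)\leq\lct_x(Y,\cI_{\Sigma/Y})+1$.
\end{proof}

\begin{remark}\label{rmk:bertini}
We will cut by hyperplanes as follows.
Let $\mu\colon X'\to X$ be a log resolution of finitely many ideals.
Let $\sum E_i$ be a simple normal crossing divisor containing the exceptional locus and the zero loci of the pulled back ideals.
Let $Y\subset X$ be the intersection of $s\leq n-2$ general hyperplane sections, and set $Y'\coloneqq\mu^{-1}(Y)$.
By Bertini's theorem and adjunction, $Y'\to Y$ is a log resolution of the restricted ideals, and $K_{Y'/Y}=K_{X'/X}|_{Y'}$.
The divisor $E_i$ meets $Y'$ if and only if $\dim\mu(E_i)\geq s$.
In this case, every component of $E_i\cap Y'$ has the same log discrepancy as $E_i$, has the same order along each of the ideals, and has center of dimension $\dim\mu(E_i)-s$.
In particular, the log canonical thresholds do not decrease when we pass from $X$ to $Y$.
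\end{remark}

\subsection{Multiplicities}
We use the following two groups of known results.
The first one is local.

\begin{theorem}\label{thm:local}
Let $V$ be a smooth variety, and let $\cM$ be a mobile linear system on $V$ with base ideal $\fa$.
Let $Z=D_1\cdot D_2$ be the intersection cycle of two general members of $\cM$.
Let $v$ be an exceptional valuation with center $S$.
Then, the following holds:
\begin{itemize}
\item[(1)] $v(\fa)\leq(A_V(v)-1)\cdot\ord_S\fa$;
\item[(2)] $4\,v(\fa)^2\leq A_V(v)^2\cdot\mult_SZ$; and
\item[(3)] if $\codim S\geq3$, then $4\,v(\fa)^2\leq(A_V(v)-1)^2\cdot\mult_SZ$.
\end{itemize}
\end{theorem}

Part (1) says that a boundary of multiplicity at most one is canonical, see \cite[3.14.1]{Kol97}.
Part (2) follows from the surface case \cite[Theorem 3.1]{Cor00} and inversion of adjunction, see the proof of \cite[Theorem 1.2]{Zhu20}.
Part (3) is the $4n^2$-inequality, see \cite[Chapter 2]{Puk13}.

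\begin{theorem}\label{thm:global}
The following holds.
\begin{itemize}
\item[(1)] Let $V\subset\pp^N$ be a hypersurface, and let $Z$ be an effective cycle of codimension $k$ on $V$ that is rationally equivalent to $bH^k$.
Assume that $V$ is smooth, or that $k+\dim\operatorname{Sing}V+1<N$.
Then, $\mult_SZ\leq b$ for every subvariety $S$ with $\dim S\geq k$ that is disjoint from $\operatorname{Sing}V$.
\item[(2)] For every effective $\qq$-divisor $D\sim_\qq H$ on $X$, the pair $(X,\frac ndD)$ is log canonical.
\end{itemize}
\end{theorem}

Part (1) is due to Pukhlikov \cite[Proposition 5]{Puk02}, and we quote it in the form of \cite[Proposition 2.1]{Suz17}.
Part (2) goes back to \cite{CP02,dFEM03}, and we quote it in the form of \cite[Corollary 1.7]{Zhu20}.

\subsection{The Noether--Fano method}
Let $f\colon X\drar B$ be a rational fibration, and let $L$ be a very ample divisor on $B$.
The push-forward of $\tilde f^*|L|$ to $X$ is a mobile linear system $\cM\subset|mH|$ for some $m>0$.
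We say that $\cM$ is \emph{associated with} $f$.

\begin{lemma}\label{lem:NF}
Let $F$ be a general fiber of $f$, and let $\fa$ be the base ideal of $\cM$.
Assume that, for some real number $\gamma>0$, every exceptional valuation over $X$ satisfies $A_X(v)-1\geq\gamma\,v(\fa)/m$.
Then, $K_F-(d-n-2+\gamma)H$ is pseudo-effective.
\end{lemma}

\begin{proof}
Let $E_i$ be the $\pi$-exceptional divisors, with valuations $v_i$.
We have
\[
mH\sim\tilde f^*L+\sum v_i(\fa)E_i,\qquad K_{\widetilde X}\sim(d-n-2)H+\sum(A_X(v_i)-1)E_i.
\]
Hence, $K_{\widetilde X}+\frac\gamma m\tilde f^*L-(d-n-2+\gamma)H$ is $\rr$-linearly equivalent to an effective divisor.
We conclude by restricting to $F$, on which $\tilde f^*L$ is trivial.
\end{proof}

\section{Proof of the main statement}

\subsection{Fibers of small degree}\label{sec:degree}
Here, we prove the first of the two inequalities.
The image of the fiber in $X$ may have arbitrary singularities.

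\begin{proposition}\label{prop:AJ}
Let $f\colon X\drar B$ be a rational fibration whose general fiber is a curve $C$ of genus $g$ and degree $e$.
Set $q\coloneqq2d-n-2$.
Then, we have
\[
e(q-e)\leq2g-2\leq e(e-3).
\]
In particular, $e\geq(q+3)/2$.
\end{proposition}

\begin{proof}
Write $C=\tilde f^{-1}(b)$ and $U\coloneqq T_bB$, and let $\iota\colon C\to X$ be the induced morphism.
Set $D\coloneqq K_{\widetilde X/X}|_C$.
This is an effective divisor, and $\cO_C(D)\simeq\omega_C(n+2-d)$.

A general linear projection maps $C$ birationally onto a plane curve $C'$ of degree $e$.
Let $\Delta\geq0$ be the conductor divisor on $C$.
Thus, the push-forward of $\cO_C(-\Delta)$ is contained in $\cO_{C'}$, and $\omega_C(\Delta)\simeq\cO_C(e-3)$.
This gives the upper bound for $2g-2$.
We prove the lower bound in three steps.

{\bf Step 1:} We show that a natural map $H^1(X,\Omega_X^{n-1})\to U\otimes H^1(C,\omega_C)$ vanishes.

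On a smooth $n$-fold, we have $\Omega^{n-1}\simeq T\otimes\omega$.
Under this identification, the pull-back of $(n-1)$-forms corresponds to the adjugate of $d\pi$, which is a map $\pi^*T_X\to T_{\widetilde X}(K_{\widetilde X/X})$.
Its composition with $d\pi$ is the natural inclusion $\pi^*T_X\to\pi^*T_X(K_{\widetilde X/X})$.
Restricting the adjugate to $C$ and composing with $d\tilde f$, we obtain
\[
\theta\colon\iota^*T_X\to U\otimes\cO_C(D).
\]
After twisting by $\iota^*\omega_X$, it induces a map
\begin{equation}\label{eq:AJ}
H^1(X,\Omega^{n-1}_X)=H^1(X,T_X\otimes\omega_X)\to U\otimes H^1(C,\omega_C).
\end{equation}
A choice of volume form on $U$ identifies $U$ with $\bigwedge^{n-2}U^\vee$.
Then, \eqref{eq:AJ} is the pull-back to $\widetilde X$ followed by the map induced by the natural quotient $\Omega_{\widetilde X}^{n-1}|_C\to\bigwedge^{n-2}U^\vee\otimes\omega_C$.

Represent a class in $H^1(X,\Omega_X^{n-1})$ by a $\bar\partial$-closed form $\alpha$ of type $(n-1,1)$.
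The current $\tilde f_*\pi^*\alpha$ is $\bar\partial$-closed of type $(n-2,0)$, so it is a holomorphic form on $B$.
Near $b$, it is given by integration along the fibers.
Thus, up to a non-zero constant, its value at $b$ is the image of $[\alpha]$ under \eqref{eq:AJ}.
On the other hand, as $0<n-2<n$, the Lefschetz hyperplane theorem gives
\[
H^0(B,\Omega_B^{n-2})\subset H^0(\widetilde X,\Omega_{\widetilde X}^{n-2})=H^0(X,\Omega_X^{n-2})=0.
\]
Therefore, the map \eqref{eq:AJ} is zero.

{\bf Step 2:} We apply Step 1 to the class $\xi\in H^1(X,T_X(-d))$ of the extension
\[
0\to T_X\to T_{\pp^{n+1}}|_X\to\cO_X(d)\to0.
\]

We have $\cO_C(D-dH)\simeq\omega_C(-q)$.
By Serre duality, we may regard
\[
\eta\coloneqq\theta(\iota^*\xi)\in U\otimes H^1(C,\omega_C(-q))
\]
as a linear map $H^0(C,\cO_C(q))\to U$.
If $Q$ is a form of degree $q$ on $\pp^{n+1}$, then $Q\xi$ lies in $H^1(X,T_X\otimes\omega_X)$, and $\eta(\iota^*Q)$ is its image under \eqref{eq:AJ}.
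Hence, $\eta(\iota^*Q)=0$.

Every section of $\cO_C(qH-\Delta)$ is a section of $\cO_{C'}(q)$.
Since $C'$ is a plane curve, such a section is the restriction of a form of degree $q$.
Thus, $\eta$ vanishes on $H^0(C,\cO_C(qH-\Delta))$.
Dually, the image of $\eta$ in $U\otimes H^1(C,\cO_C(D+\Delta-dH))$ is zero.

{\bf Step 3:} We produce a line bundle of large degree inside the normal bundle of $C$ in $\pp^{n+1}$.

Let $T'\subset\iota^*T_X$ be the saturation of $T_C$, so that $\deg T'\geq2-2g$.
Define the vector bundles $\cN_X\coloneqq\iota^*T_X/T'$ and $\cN_\pp\coloneqq\iota^*T_{\pp^{n+1}}/T'$.
They fit into an extension
\[
0\to\cN_X\to\cN_\pp\to\cO_C(d)\to0,
\]
whose class $\bar\xi$ is the image of $\iota^*\xi$.
Since $U\otimes\cO_C=T_{\widetilde X}|_C/T_C$, the differential $d\pi$ induces a map $U\otimes\cO_C\to\cN_X$.
By Step 1, its composition with $\theta$ is the projection $\iota^*T_X\to\cN_X$ followed by the inclusion $\cN_X\to\cN_X(D)$.
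Then, by Step 2, the image of $\bar\xi$ in $H^1(C,\cN_X(D+\Delta-dH))$ is zero.
This means that the inclusion
\[
\Lambda\coloneqq\cO_C(dH-D-\Delta)\to\cO_C(d)
\]
lifts to an injection $\Lambda\to\cN_\pp$.
As $D+\Delta\sim(n-1-d+e)H$, we have $\deg\Lambda=e(q-e+3)$.

The bundle $\cN_\pp(-1)$ is a quotient of $\iota^*T_{\pp^{n+1}}(-1)$, so it is globally generated.
Hence, its quotient by the saturation of $\Lambda(-1)$ has non-negative degree.
It follows that
\[
e(q-e+2)=\deg\Lambda(-1)\leq\deg\cN_\pp(-1)=2e-\deg T'\leq2e+2g-2,
\]
which is the desired inequality.
\end{proof}

\subsection{Mobile linear systems in index one}\label{sec:mobile}
In this subsection and in the next one, we assume that $d=n+1$ and $n\geq40$.
We fix a mobile linear system $\cM\subset|mH|$ with $m>0$ and base ideal $\fa$.
We denote by $Z$ the intersection cycle of two general members.
By Theorem \ref{thm:global}.(1), we have
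\begin{equation}\label{eq:multZ}
\mult_SZ\leq m^2\quad\text{whenever }\dim S\geq2.
\end{equation}

\begin{proposition}\label{prop:X}
Every valuation $v$ over $X$ satisfies $A_X(v)\geq\frac74\,v(\fa)/m$.
If $\codim c_X(v)\geq3$, then $A_X(v)-1\geq\sqrt2\,v(\fa)/m$.
\end{proposition}

\begin{proof}
Write $\phi(v)\coloneqq v(\fa)/m$.
We look for constants $c_s\leq2$ such that $A_X(v)\geq c_s\phi(v)$ whenever $\dim c_X(v)\geq s$.
If $v$ is not exceptional, then $\phi(v)=0$.
So, by \eqref{eq:multZ} and Theorem \ref{thm:local}.(2), we may take $c_2=2$.

Let $s\in\{0,1\}$, and assume that $c_{s+1}$ has been found.
Fix a rational number $0<c<c_{s+1}$, and let $v$ be a valuation with $\dim c_X(v)=s$ and $A_X(v)\leq c\phi(v)$.
Cut $X$ by $s$ general hyperplanes, as in Remark \ref{rmk:bertini}, using a resolution on which $v$ appears.
We get a smooth hypersurface $Y\subset\pp^{n+1-s}$ with $K_Y\sim(s-1)H$, and a valuation $w$ over $Y$ with $A_Y(w)=A_X(v)$ and $w(\fa|_Y)=v(\fa)$.

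Let $\Sigma\subset Y$ be the subscheme defined by $\cJ\coloneqq\cJ((\fa|_Y)^{c/m})$.
It contains the center of $w$, and it is finite because $c<c_{s+1}$.
As $c<2$, Nadel vanishing gives $H^1(Y,\cJ(s+1))=0$.
Thus, Lemma \ref{lem:finite} applies with $k=s+1$, and we get
\begin{equation}\label{eq:lambda}
\lct(Y,\cJ)\geq\lambda_s\coloneqq\frac{n+1-s}{s+2}-1.
\end{equation}
By \eqref{eq:multiplier}, we have $A_X(v)\geq\lambda_s\,w(\cJ)\geq\lambda_s(c\phi(v)-A_X(v))$.
That is,
\[
A_X(v)\geq c\Big(1-\frac{s+2}{n+1-s}\Big)\phi(v).
\]
This inequality also holds if $A_X(v)>c\phi(v)$.
Letting $c$ tend to $c_{s+1}$, we may take $c_s=c_{s+1}\big(1-\frac{s+2}{n+1-s}\big)$.
Hence,
\[
c_0=2\Big(1-\frac3n\Big)\Big(1-\frac2{n+1}\Big)\geq2\Big(1-\frac5n\Big)\geq\frac74.
\]

Now, assume that $\codim c_X(v)\geq3$.
If $\dim c_X(v)\geq2$, then $A_X(v)-1\geq2\phi(v)$ by \eqref{eq:multZ} and Theorem \ref{thm:local}.(3).
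Otherwise, $A_X(v)\geq n-1\geq39$, and so $A_X(v)-1\geq\frac{38}{39}\cdot\frac74\,\phi(v)\geq\sqrt2\,\phi(v)$.
\end{proof}

It remains to understand the centers of codimension two.

\begin{lemma}\label{lem:linear}
Let $P\subset X$ be a subvariety of codimension two such that $\nu\coloneqq\ord_P\fa>m/\sqrt2$.
Then, $P$ is the scheme-theoretic intersection of $X$ with a linear subspace of codimension two.
\end{lemma}

\begin{proof}
We have $Z\geq\nu^2P$, with $2\nu^2>m^2$ and $\deg Z=m^2d$.
Hence, $\deg P<2d$.
By the Lefschetz hyperplane theorem, $H^4(X,\zz)$ is generated by $H^2$.
So, $[P]=H^2$ and $\deg P=d$.
Similarly, \eqref{eq:multZ} gives $\mult_SP<2$ whenever $\dim S\geq2$.
Thus, the singular locus of $P$ has dimension at most one.

Cutting by two general hyperplanes, we obtain smooth varieties $P'\subset X'\subset\pp^{n-1}$, with $\dim P'=n-4$.
Barth's theorem \cite{Bar70} states that a smooth $k$-fold in $\pp^N$ has the same rational cohomology as $\pp^N$ in degrees at most $2k-N$.
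Hence, $H^2(P',\qq)=\qq H$.
Set $\cN\coloneqq\cN_{P'/X'}(-1)$, and write $c_1(\cN)=uH$ with $u\in\qq$.
By the self-intersection formula, $c_2(\cN_{P'/X'})=[P']|_{P'}=H^2$.
It follows that $c_2(\cN)=-uH^2$.

The bundle $\cN_{P'/\pp^{n-1}}(-1)$ is an extension of $\cO_{P'}(d-1)$ by $\cN$.
Therefore, its second and third Chern classes are
\[
(d-2)uH^2\qquad\text{and}\qquad-(d-1)uH^3.
\]
This bundle is globally generated, so both classes have non-negative degree.
Thus, $u=0$.

By adjunction, $K_{P'}\equiv K_{X'}|_{P'}+2H\equiv(d-n+2)H$.
So, a general curve section $\Gamma$ of $P'$ has degree $d$ and satisfies $\deg K_\Gamma=d(d-3)$.
By Castelnuovo's bound, $\Gamma$ is a plane curve.
Hence, $P$ spans a linear space $\Pi$ of dimension $n-1$.
The scheme $X\cap\Pi$ is a hypersurface of degree $d$ in $\Pi$ containing $P$, so it is equal to $P$.
\end{proof}

\subsection{The case of a linear section}\label{sec:pencil}
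We keep the notation of \S\ref{sec:mobile}, and we assume that $P$ and $\nu$ are as in Lemma \ref{lem:linear}.
We also assume that the rational map defined by $\cM$ has image of dimension at least two.

Let $\sigma\colon X^+\to X$ be the blow-up of $P$.
It is a hypersurface in $X\times\pp^1$, and the fibers of the projection $p\colon X^+\to\pp^1$ are the hyperplane sections of $X$ containing $P$.
These fibers have isolated singularities.
Hence, they are integral, and $X^+$ is normal and Gorenstein.
Let $G$ be the class of a fiber of $p$.
The exceptional divisor $E=P\times\pp^1$ is prime and Cartier, and we have
\[
E\sim H-G,\qquad K_{X^+}=\sigma^*K_X+E\sim-G.
\]
The ideal $\cI_P$ is the base ideal of a mobile pencil in $|H|$.
So, Proposition \ref{prop:X} gives $\lct(X,\cI_P)\geq\frac74$.
Thus, every valuation satisfies
\begin{equation}\label{eq:compare}
A_{X^+}(v)=A_X(v)-v(\cI_P)\geq\tfrac37A_X(v).
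\end{equation}
In particular, $X^+$ is klt.

Set $a\coloneqq m-\nu$.
The strict transform of $\cM$ is a mobile linear system $\cM^+\subset|aH+\nu G|$, and we denote its base ideal by $\fa^+$.
Restricting to a general fiber of $p$, we see that $a\geq0$.
If $a=0$, then $\cM^+$ is pulled back from $\pp^1$, against our assumption.
Therefore, $a>0$.

\begin{proposition}\label{prop:Xplus}
Every valuation $v$ over $X^+$ satisfies
\[
A_{X^+}(v)-1\geq(\sqrt2-1)\,v(\fa^+)/a.
\]
\end{proposition}

\begin{proof}
Write $\psi(v)\coloneqq v(\fa^+)/a$.
We argue according to the dimension of the center of $v$ on $X$.

{\bf Step 1:} We show that $A_{X^+}(v)-1\geq\psi(v)$ if $\dim c_X(v)\geq3$.

Let $T\subset X^+$ be the closed set of points $x$ such that either $p$ is not smooth at $x$, or $p$ is smooth at $x$ and $\ord_x\fa^+>a$.
Let $G_t$ be any fiber of $p$.
As $\cM^+$ is mobile and $G_t$ is integral, some member of $\cM^+$ restricts to a divisor $D_t\in|aH|$ on $G_t$.
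At a smooth point $x$ of $G_t$, we have $\ord_x\fa^+\leq\mult_xD_t$.
By Theorem \ref{thm:global}.(1), the set $T\cap G_t$ contains no curve disjoint from the finite set $\operatorname{Sing}G_t$.
Hence, $\dim(T\cap G_t)\leq1$ for every $t$, and $\dim T\leq2$.

It follows that the generic point of $c_{X^+}(v)$ is not in $T$.
If $v$ is exceptional over $X^+$, we conclude by Theorem \ref{thm:local}.(1).
Otherwise, both sides of the inequality vanish.

{\bf Step 2:} We reduce the smaller centers to a statement on finite schemes.

We look for constants $c_s\leq1$ such that $A_{X^+}(v)\geq c_s\psi(v)$ whenever $\dim c_X(v)\geq s$.
By Step 1, we may take $c_3=1$.
Let $s\in\{0,1,2\}$, and assume that $c_{s+1}$ has been found.
Fix a rational number $0<c<c_{s+1}$, and let $v$ be a valuation with $\dim c_X(v)=s$ and $A_{X^+}(v)\leq c\psi(v)$.

We apply Remark \ref{rmk:bertini} to a log resolution of $\fa$ and $\cI_P$ on which $v$ appears.
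This resolution factors through $X^+$.
Let $Y\subset\pp^{n+1-s}$ be the resulting section of $X$, and let $Y^+\subset Y\times\pp^1$ be its preimage in $X^+$.
Then, $Y^+$ is the blow-up of $P\cap Y$.
It is normal and Gorenstein, and $K_{Y^+}\sim sH-G$.
Since $\lct(Y,\cI_P|_Y)\geq\frac74$, the inequality \eqref{eq:compare} holds for $Y^+\to Y$ as well.
Moreover, there is a valuation $w$ over $Y^+$ with $A_{Y^+}(w)=A_{X^+}(v)$ and $w(\fa^+|_{Y^+})=v(\fa^+)$.

Let $W\subset Y^+$ be the subscheme defined by $\cJ\coloneqq\cJ((\fa^+|_{Y^+})^{c/a})$.
It contains the center of $w$.
As $c<c_{s+1}$, the image of $W$ in $Y$ is finite.
Thus, $W$ is finite over $\pp^1$.
Over $\pp^1$, the divisor
\[
(s+1)H-K_{Y^+}-\tfrac ca(aH+\nu G)
\]
is numerically equivalent to the relatively ample divisor $(1-c)H$.
By relative Nadel vanishing, we get
\begin{equation}\label{eq:nadel}
R^1p_*\big(\cJ\otimes\cO_{Y^+}((s+1)H)\big)=0.
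\end{equation}

Choose a closed point $x\in c_{Y^+}(w)$.
Let $G_x\subset Y^+$ be the fiber through $x$, and let $\Sigma\coloneqq W\cap G_x$ be the scheme-theoretic intersection.
Let $\Omega\subset\pp^1$ be an affine neighborhood of $p(x)$, and denote by $Y^+_\Omega$ and $W_\Omega$ the preimages of $\Omega$.
By \eqref{eq:nadel} and the fact that $W_\Omega$ is affine, both maps
\[
H^0(Y^+_\Omega,\cO((s+1)H))\to H^0(W_\Omega,\cO((s+1)H))\to H^0(\Sigma,\cO_\Sigma(s+1))
\]
are surjective.
The composition factors through $H^0(G_x,\cO(s+1))$.
Now, $\sigma$ identifies $G_x$ with a hyperplane section of $Y$, which is a complete intersection.
Hence, we may regard $\Sigma$ as a finite subscheme of $Y$, and the forms of degree $s+1$ surject onto $H^0(\Sigma,\cO_\Sigma(s+1))$.
By Lemma \ref{lem:finite}, we have $\lct(Y,\cI_{\Sigma/Y})\geq\lambda_s$, where $\lambda_s$ is given by the formula in \eqref{eq:lambda}.

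{\bf Step 3:} We transfer this bound from $Y$ to $Y^+$, and we find $c_s$.

By construction, $\cI_{\Sigma/Y}\cdot\cO_{Y^+}\subset\cJ+\cI_{G_x}$.
So, every valuation $u$ over $Y^+$ satisfies
\[
A_{Y^+}(u)\geq\tfrac37A_Y(u)\geq\tfrac37\lambda_s\,u(\cI_{\Sigma/Y})\geq\tfrac37\lambda_s\,u(\cJ+\cI_{G_x}).
\]
Since $G_x$ is a Cartier divisor through $x$, we have $\lct_x(Y^+,\cI_{G_x})\leq1$.
Then, \eqref{eq:sum} gives
\[
\lct_x(Y^+,\cJ)\geq\tfrac37\lambda_s-1.
\]
As $n\geq40$, we have $\lambda_2\geq\frac{35}4$, $\lambda_1\geq\frac{37}3$, and $\lambda_0\geq\frac{39}2$.
In particular, the right-hand side is positive.
The center of $w$ contains $x$.
Thus, by \eqref{eq:multiplier},
\[
A_{X^+}(v)\geq\big(\tfrac37\lambda_s-1\big)\big(c\psi(v)-A_{X^+}(v)\big),
\]
that is, $A_{X^+}(v)\geq c\big(1-\frac7{3\lambda_s}\big)\psi(v)$.
This also holds if $A_{X^+}(v)>c\psi(v)$.
Letting $c$ tend to $c_{s+1}$, we may take $c_s=c_{s+1}\big(1-\frac7{3\lambda_s}\big)$.

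{\bf Step 4:} We conclude the proof.

By Step 3, we have
\[
c_0\geq\frac{11}{15}\cdot\frac{30}{37}\cdot\frac{103}{117}>\frac12.
\]
By Step 1, we may assume that $\dim c_X(v)\leq2$.
Then, \eqref{eq:compare} gives $A_{X^+}(v)\geq\frac37(n-2)>16$.
Therefore,
\[
A_{X^+}(v)-1\geq\tfrac{15}{16}A_{X^+}(v)\geq\tfrac{15}{32}\,\psi(v)\geq(\sqrt2-1)\,\psi(v).\qedhere
\]
\end{proof}

\subsection{Main proof}\label{sec:main}
We first put together the results of \S\ref{sec:mobile} and \S\ref{sec:pencil}.

\begin{proposition}\label{prop:positive}
Assume that $d=n+1$ and $n\geq40$.
Let $f\colon X\drar B$ be a rational fibration with $\dim B\geq2$, and let $F$ be a general fiber.
Then, $K_F-(\sqrt2-1)H$ is pseudo-effective.
\end{proposition}

\begin{proof}
Let $\cM\subset|mH|$ be the linear system associated with $f$ and a very ample divisor $L$ on $B$, and let $\fa$ be its base ideal.

First, assume that $\ord_P\fa\leq m/\sqrt2$ for every subvariety $P$ of codimension two.
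Then, every exceptional valuation satisfies $A_X(v)-1\geq\sqrt2\,v(\fa)/m$.
Indeed, this follows from Theorem \ref{thm:local}.(1) if the center has codimension two, and from Proposition \ref{prop:X} otherwise.
We conclude by Lemma \ref{lem:NF}.

Now, assume that $\nu=\ord_P\fa>m/\sqrt2$ for some $P$.
As $\dim B\geq2$, we are in the situation of \S\ref{sec:pencil}.
Set $\epsilon\coloneqq\sqrt2-1$, and notice that $a=m-\nu<\epsilon\nu$.
Pseudo-effectivity is preserved by birational push-forward, so we may assume that $\pi$ factors through $X^+$.
Let $E_i$ be the exceptional divisors of $\widetilde X\to X^+$, with valuations $v_i$.
We have
\[
aH+\nu G\sim\tilde f^*L+\sum v_i(\fa^+)E_i,\qquad K_{\widetilde X}\sim-G+\sum(A_{X^+}(v_i)-1)E_i.
\]
It follows that
\[
K_{\widetilde X}+\frac\epsilon a\tilde f^*L-\epsilon H\sim_\rr\Big(\frac{\epsilon\nu}a-1\Big)G+\sum\Big(A_{X^+}(v_i)-1-\frac\epsilon a\,v_i(\fa^+)\Big)E_i.
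\]
The coefficient of $G$ is positive, and the other coefficients are non-negative by Proposition \ref{prop:Xplus}.
The claim follows by restricting to $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\colon X\drar B$ be a rational fibration whose general fiber is a curve $C$ of genus $g$ and degree $e$.
Let $\cM\subset|mH|$ be associated with $f$, and let $\fa$ be its base ideal.
As before, we set $q=2d-n-2$.

{\bf Step 1:} We prove (1).

Here, $q=n$ and $\dim B=n-1\geq2$.
If $e\geq n$, Proposition \ref{prop:positive} gives $2g-2\geq(\sqrt2-1)n$.
If $e\leq n-1$, Proposition \ref{prop:AJ} gives
\[
2g-2\geq e(n-e)\geq n-1\geq(\sqrt2-1)n.
\]

{\bf Step 2:} We prove (2).

Assume first that $e\leq d-1$.
By Proposition \ref{prop:AJ}, we have $e>q/2$.
The function $t\mapsto t(q-t)$ is decreasing for $t\geq q/2$.
So, the same proposition gives
\[
2g-2\geq e(q-e)\geq(d-1)(q-d+1)=(d-1)(d-n-1).
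\]

Now, assume that $e\geq d$, and let $v$ be an exceptional valuation with center $S$.
If $\dim S\geq1$, then $\ord_S\fa\leq m$ by Theorem \ref{thm:global}.(1).
Hence, by Theorem \ref{thm:local}.(1), we have
\begin{equation}\label{eq:curves}
A_X(v)-1\geq v(\fa)/m\qquad\text{if }\dim c_X(v)\geq1.
\end{equation}
If $S$ is a point, then $A_X(v)\geq n$.
By Theorem \ref{thm:global}.(2), we get
\[
A_X(v)-1\geq\frac{n-1}n\,A_X(v)\geq\frac{n-1}d\cdot\frac{v(\fa)}m.
\]
Thus, Lemma \ref{lem:NF} applies with $\gamma=(n-1)/d$, and
\[
2g-2\geq(d-n-2+\gamma)e\geq d(d-n-2)+n-1=(d-1)(d-n-1)-2.
\]
In both cases, we have $g\geq\frac12(d-1)(d-n-1)$.

{\bf Step 3:} We prove (3).

Here, $q=2d-5$, so Proposition \ref{prop:AJ} gives $e\geq d-1$.
Notice that $g=\frac12(d-2)(d-3)$ if and only if $2g-2=(d-1)(d-4)$.

Assume that $e\geq d$.
The intersection cycle of two general members of $\cM$ has degree $dm^2$, so its multiplicity at any point is at most $dm^2$.
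By Theorem \ref{thm:local}.(3), every valuation centered at a point satisfies $A_X(v)-1\geq\frac2{\sqrt d}\,v(\fa)/m$.
Together with \eqref{eq:curves}, this shows that Lemma \ref{lem:NF} applies with $\gamma=2/\sqrt d<1$.
Hence,
\[
2g-2\geq d(d-5)+2\sqrt d>d(d-5)+4=(d-1)(d-4).
\]

Assume that $e=d-1$.
Then, the two bounds in Proposition \ref{prop:AJ} coincide, and $2g-2=e(e-3)=(d-1)(d-4)$.
By Castelnuovo's bound, the image of $C$ lies in a plane.
This plane is not contained in $X$, since $\operatorname{Pic}(X)=\zz H$.
So, it meets $X$ along the image of $C$ and a residual line.

This proves the lower bound, and it shows that $X$ contains a line if equality holds.
Conversely, assume that $X$ contains a line.
The Stein factorization of the projection from this line is a rational fibration in plane curves of degree at most $d-1$.
Thus, $\fibgen(X)\leq\frac12(d-2)(d-3)$.
\end{proof}

It remains to prove the two corollaries.

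\begin{proof}[Proof of Corollary \ref{cor:CY}]
The first claim is Theorem \ref{thm:main}.(2) with $d=n+2$.
The second one follows from Theorem \ref{thm:main}.(3), as every quintic threefold contains a line.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:volume}]
Set $k\coloneqq\dim F$.
The divisor $H$ is nef and big on $F$.
By Proposition \ref{prop:positive}, the divisor $K_F$ is big, and $\vol(K_F)\geq(\sqrt2-1)^k\,(H^k\cdot F)$.

Consider the product of the given fibration with a general linear projection $X\drar\pp^{k-1}$.
By Bertini's theorem, this is a rational fibration $X\drar B\times\pp^{k-1}$ whose general fiber is a curve of degree $H^k\cdot F$.
Then, Proposition \ref{prop:AJ} gives $H^k\cdot F\geq(n+3)/2$.
\end{proof}

\end{document}
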